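\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\Cz}{\mathscr{C}_0}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}

\begin{document}

\title[Fluctuations in the Euler scaling]{Nonequilibrium fluctuations of
asymmetric lattice gases in the Euler scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

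\begin{abstract}
For one-dimensional lattice gases with product invariant measures, we prove
that the fluctuations around a smooth solution of the Euler equation obey the
linearized equation. The dynamics need not be attractive. With one conservation
law the flux is arbitrary. With several, we impose a condition on the coupling
of the modes, and we show by an example that the statement is false without it.
\end{abstract}

\maketitle

\section{Introduction}

Hydrodynamic limits are laws of large numbers, and the central limit theorem
which should accompany them out of equilibrium is a long-standing problem
\cite[Chapter 11]{kl}. Least is known for asymmetric dynamics, whose
macroscopic equations are hyperbolic.

Consider a lattice gas on $\T_n=\Z/n\Z$ with $q$ conserved quantities, let
$\zeta_x\in\Z^q$ be their values at site $x$, and accelerate time by $n$. If
the dynamics is locally ergodic and has product invariant measures, Yau's
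relative entropy method \cite{y,tv} shows that the density follows the Euler
equation
\begin{equation}\label{euler}
\partial_t u+\partial_\theta J(u)=0,\qquad \theta\in\T=\R/\Z,
\end{equation}
as long as the solution is smooth. The fluctuation field is
\begin{equation}\label{field}
Y^n_t(\varphi)=\frac1{\sqrt n}\sum_{x\in\T_n}\varphi(x/n)\cdot
\{\zeta_x(t)-u(t,x/n)\}.
\end{equation}
Fluctuating hydrodynamics \cite{sp91} predicts that no noise survives on this
time scale, so that $Y^n$ converges to a solution of
\begin{equation}\label{lin}
\partial_tY+\partial_\theta\big(J'(u)\,Y\big)=0 .
\end{equation}
The same principle underlies the ballistic macroscopic fluctuation theory of
Doyon, Perfetto, Sasamoto and Yoshimura \cite{dpsy}.

For constant $u$ the prediction is well understood, see for instance
\cite{ff,ox}. For non-constant $u$ it has been established in models with a
special structure. Boldrighini and Wick \cite{bw} treated hard rods.
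Rezakhanlou \cite{r} and Sepp\"al\"ainen \cite{se} treated the totally
asymmetric simple exclusion process and Hammersley's process, also after the
appearance of shocks, through variational formulas which come from
monotonicity. We know of no such result for a class of non-attractive lattice
gases with nonlinear flux, whether with one conservation law or with several.

In the diffusive scaling a robust method is available. Jara and Menezes
\cite{jm} estimated the entropy of the process relative to a product measure by
spreading one factor of each local product over a large block, along a flow.
Jara, Landim and Tsunoda \cite{jlt} combined this estimate with an orthogonal
expansion of the entropy production for speed-change dynamics. They obtained
entropy bounds sharp enough to follow perturbations which the hydrodynamic
limit does not see. Their scheme is our starting point.

Let $H_n$ be the relative entropy and $D_n$ the Dirichlet form. In the Euler
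scaling, with blocks of length $m$, the scheme gives essentially
\begin{equation*}
H_n'+nD_n\le C\big\{\sqrt{D_n}\,\sqrt{m^2H_n+mn}+H_n+n/m\big\}.
\end{equation*}
The best choice, $m=\sqrt n$, yields $H_n=O(\sqrt n)$, whereas \eqref{lin}
requires $o(\sqrt n)$. The order $\sqrt n$ counts the Fourier modes of
wavelength larger than $\sqrt n$. A finite diffusivity cannot bring these modes
back to local equilibrium in a time of order $n$, and each of them may then
carry an entropy of order one.

We prove here that $H_n=o(\sqrt n)$ and deduce \eqref{lin}. For $q=1$ this
holds for every locally ergodic, finite-range lattice gas with finitely many
states per site and product invariant measures. For $q\ge2$ it holds under a
condition on $J''$, satisfied by all strictly hyperbolic, genuinely nonlinear
systems. We also exhibit a strictly hyperbolic gas with two conservation laws
for which $H_n$ is of order $\sqrt n$ and \eqref{lin} is false.

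The gain comes from the divergence of the diffusivity. In dimension at least
three, Esposito, Marra and Yau \cite{emy} and Landim and Yau \cite{ly}
decomposed the current of the asymmetric exclusion process into a gradient and
a term $Lg$ in the range of the generator. We show that in dimension one,
wherever the flux is nonlinear, \emph{the gradient itself} is a limit of terms
$Lg$. What the flow produces at scale $\sqrt n$ is precisely a gradient
multiplied by a slowly varying weight. An integration by parts in time
therefore removes it.

Several ingredients have antecedents. The approximation takes place in a
version of the non-gradient seminorm of Quastel \cite{q} and Varadhan \cite{v}.
The function $g$ is quadratic, like the test functions in the superdiffusive
lower bounds of Landim, Quastel, Salmhofer and Yau \cite{lqsy} and of Quastel
and Valk\'o \cite{qv}, and our formula for $Lg$ is a lattice form of the
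K\'arm\'an--Howarth relation. The coupling constants in our hypothesis are
those of mode-coupling theory \cite{sp14,psss}. The mechanism of the
counterexample is known from harmonic chains with conservative noise
\cite{bgj}. For nonequilibrium fluctuations in the diffusive scaling we refer
to Chang and Yau \cite{cy}, to \cite{jm}, and to Landim and Sethuraman
\cite{ls}.

Our argument gives no rate of convergence and stops at the first shock. Both
questions remain open.

\section{Notation and results}

\subsection{Model}

Fix a finite set $S$ and an integer $R\ge1$. Let $\Omega_n=S^{\T_n}$ and
$B_x=\{x,\dots,x+R\}$. For $\xi\in S^{R+1}$, let $\eta^{x,\xi}$ be the
configuration equal to $\xi$ on $B_x$ and to $\eta$ elsewhere. Given rates
$c:S^{R+1}\times S^{R+1}\to[0,\infty)$, set
\begin{equation*}
(Lf)(\eta)=\sum_x\sum_\xi c(\eta|_{B_x},\xi)\,\{f(\eta^{x,\xi})-f(\eta)\}.
\end{equation*}
The same formula defines $L$ on cylinder functions on $S^\Z$. A move of
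positive rate is called a \emph{transition}. We assume the following, which is
the finite-range version of the setting of \cite{tv}.
\begin{itemize}
\item[(H1)] There is $\zeta:S\to\Z^q$, with $1,\zeta^1,\dots,\zeta^q$ linearly
independent, such that transitions preserve $\sum_x\zeta_x$, where
$\zeta_x=\zeta(\eta_x)$.
\item[(H2)] There is a strictly positive probability $\pi$ on $S$ such that
$\pi^{\otimes\T_n}$ is invariant for all large $n$.
\item[(H3)] If an interval $I$ has at least $R+1$ sites, any two configurations
of $S^I$ with the same $\sum_{x\in I}\zeta_x$ are joined by a chain of
transitions and reversed transitions in blocks $B_x\subset I$.
\end{itemize}
Since $R$ may be increased, it suffices to check (H3) for long intervals.

For $\lambda\in\R^q$ let $P(\lambda)=\log\sum_s\pi(s)e^{\lambda\cdot\zeta(s)}$.
The map $\lambda\mapsto\rho=P'(\lambda)$ is a diffeomorphism onto the interior
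$\mathscr U$ of the convex hull of $\zeta(S)$. Let
$\pi_\rho=e^{\lambda\cdot\zeta-P(\lambda)}\pi$, let $\chi(\rho)=P''(\lambda)$
be the covariance matrix of $\zeta$ under $\pi_\rho$, and let $\nu_\rho$ be the
product measure with marginals $\pi_\rho$. Each $\nu_\rho$ is invariant. For a
cylinder function $F$, write $(\tau_xF)(\eta)=F(\eta_{x+\cdot})$ and
\begin{equation*}
\widetilde F(\rho)=E_{\nu_\rho}[F],\qquad
F^\circ_\rho=F-\widetilde F(\rho)-\widetilde F'(\rho)(\zeta_0-\rho),\qquad
\nabla F=\tau_{-1}F-F.
\end{equation*}
We have $L\zeta_0=\nabla j$, where
\begin{equation}\label{current}
j(\eta)=\sum_{x=1-R}^0\sum_\xi c(\eta|_{B_x},\xi)\sum_{y=1}^{x+R}
\{\zeta(\eta^{x,\xi}_y)-\zeta(\eta_y)\}.
\end{equation}
The flux in \eqref{euler} is $J=\widetilde j$. The Onsager relations \cite{tv},
whose proof is recalled in Section \ref{sec-adj}, state that
\begin{equation}\label{onsager}
J(P'(\lambda))=\Pi'(\lambda)
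\end{equation}
for some smooth $\Pi:\R^q\to\R$. Thus $J'(\rho)\chi(\rho)$ is symmetric, and
there are real numbers $\fc_\alpha$ and vectors $l_\alpha$,
$1\le\alpha\le q$, with
\begin{equation*}
J'(\rho)^{\mathsf T}l_\alpha=\fc_\alpha l_\alpha,\qquad
l_\alpha\cdot\chi(\rho)\,l_\beta=\delta_{\alpha\beta}.
\end{equation*}
The vectors $r_\alpha=\chi(\rho)l_\alpha$ are right eigenvectors of $J'(\rho)$.
Define the \emph{normal modes} and the \emph{coupling constants} by
\begin{equation}\label{modes}
\phi^\alpha=l_\alpha\cdot(\zeta-\rho),\qquad
\Gamma^\alpha_\beta=l_\alpha\cdot J''(\rho)(r_\beta,r_\beta).
\end{equation}
We call $\rho$ \emph{regular} if the $\fc_\alpha$ are distinct and, for each
$\alpha$,
\begin{equation}\label{regular}
\Gamma^\alpha_\beta=0\ \text{ for all }\beta
\quad\Longrightarrow\quad
\Gamma^\beta_\alpha=0\ \text{ for all }\beta .
\end{equation}
In words, if the current of a mode contains the square of no mode, then the
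square of that mode appears in no current. \emph{If $q=1$, every density is
regular.}

\subsection{Main results}

Fix a smooth solution $u:[0,T]\times\T\to\mathscr U$ of \eqref{euler}, and
define $\lambda_t(\theta)$ by $u=P'(\lambda)$. Let $\nu^n_t$ be the product
measure on $\Omega_n$ with marginals $\pi_{u(t,x/n)}$. Denote by $\PP_\mu$ the
law on $[0,T]$ of the chain with generator $nL$ started from $\mu$, by
$S^n_t$ its semigroup, and by $H(\cdot\,|\,\cdot)$ the relative entropy. The
last hypothesis, which is void for $q=1$, reads
\begin{itemize}
\item[(H4)] $u(t,\theta)$ is regular for almost every $(t,\theta)$.
\end{itemize}

\begin{theorem}\label{t-ent}
Assume {\rm(H1)--(H4)}. If $H(\mu^n|\nu^n_0)=o(\sqrt n)$, then
\begin{equation*}
\sup_{t\le T}H(\mu^nS^n_t\,|\,\nu^n_t)=o(\sqrt n).
\end{equation*}
\end{theorem}

The second result is the Boltzmann--Gibbs principle. For a cylinder function
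$F$ and a function $G$ on $[0,T]\times\T$, both scalar or both $\R^q$-valued,
let
\begin{equation*}
V_t(F,G)=\sum_{x\in\T_n}G(t,x/n)\cdot\tau_xF^\circ_{u(t,x/n)} .
\end{equation*}

\begin{theorem}\label{t-bg}
Assume {\rm(H1)--(H4)}. For every $F$ and $\delta>0$ there is $c>0$ such that,
for all large $n$ and all $G$ with $\|G\|_{C^1}\le1$,
\begin{equation*}
\PP_{\nu^n_0}\Big[\sup_{t\le T}\Big|\int_0^tV_s(F,G)(\eta(s))\,ds\Big|
>\delta\sqrt n\Big]\le e^{-c\sqrt n}.
\end{equation*}
\end{theorem}

For $\varphi\in C^\infty(\T,\R^q)$, let $s\mapsto\varphi_{s,t}$ solve the
adjoint of \eqref{lin},
\begin{equation}\label{back}
\partial_s\varphi_{s,t}+J'(u(s,\cdot))^{\mathsf T}\partial_\theta\varphi_{s,t}=0,
\qquad\varphi_{t,t}=\varphi .
\end{equation}
Multiplied by $\chi(u)$, this linear system is symmetric hyperbolic. Hence
$\varphi_{s,t}(\theta)$ exists and is smooth on $[0,T]^2\times\T$. The solution
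of \eqref{lin} is $Y_t(\varphi)=Y_0(\varphi_{0,t})$.

\begin{theorem}\label{t-clt}
Assume {\rm(H1)--(H4)} and $H(\mu^n|\nu^n_0)=o(\sqrt n)$. For every smooth
$\varphi$,
\begin{equation*}
\sup_{t\le T}\big|Y^n_t(\varphi)-Y^n_0(\varphi_{0,t})\big|\longrightarrow0
\quad\text{in $\PP_{\mu^n}$-probability.}
\end{equation*}
If $\mu^n=\nu^n_0$, the processes $Y^n_\cdot(\varphi)$ converge in law in the
Skorokhod topology, jointly for finitely many $\varphi$, to the centered
Gaussian solution of \eqref{lin} with covariance
\begin{equation*}
E[Y_s(\varphi)Y_t(\psi)]=\int_\T\varphi_{0,s}\cdot\chi(u(0,\theta))\,
\psi_{0,t}\,d\theta .
\end{equation*}
\end{theorem}

To see that (H4) cannot be dropped, consider the following gas. A site carries
$(\sigma_x,\kappa_x)\in\{-1,0,1\}\times\{0,1\}$, and
$\zeta=(\sigma,\sigma^2+\kappa)$. On each bond, each of the following moves has
rate one: the exchange of $\sigma_x$ and $\sigma_{x+1}$; the jump
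$(\kappa_x,\kappa_{x+1}):(1,0)\to(0,1)$; and the two reactions
\begin{equation*}
(\sigma_x,\sigma_{x+1};\kappa_x,\kappa_{x+1}):\quad
(1,-1;0,0)\rightleftarrows(0,0;1,1).
\end{equation*}

\begin{theorem}\label{t-cex}
This gas satisfies {\rm(H1)--(H3)}. Let $u$ be a smooth solution of its Euler
equation with $u^1\equiv0$, and let $t$ be such that
$u(t,\cdot)\not\equiv u(0,\cdot)$. There is $c>0$ such that
$H(\nu^n_0S^n_t|\nu^n_t)\ge c\sqrt n$ for all large $n$ and, with
$\varphi=\lambda_t$,
\begin{equation*}
\lim_{n\to\infty}\PP_{\nu^n_0}\big[Y^n_t(\varphi)\le
Y^n_0(\varphi_{0,t})-c\big]=1 .
\end{equation*}
\end{theorem}

\begin{remark}
For $q=1$, Theorem \ref{t-clt} covers all irreducible finite-range exclusion
processes, and the speed-change processes of \cite{jlt} with positive rates and
asymmetry of order one. The flux may have inflection points. In this case
$\varphi_{0,t}(\theta)=\varphi(\theta+tJ'(u(0,\theta)))$.
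\end{remark}

\begin{remark}
Genuine nonlinearity means that $\Gamma^\alpha_\alpha\ne0$ for all $\alpha$,
and implies \eqref{regular}. For example, let $S=\{-1,0,1\}$, and exchange
$\eta_x$ and $\eta_{x+1}$ at rate $(\eta_{x+1}-\eta_x)_+$. The Euler equation
is the Leroux system \cite{ft}, which is strictly hyperbolic and genuinely
nonlinear on $\mathscr U$. No artificial viscosity is needed in Theorem
\ref{t-clt}.
\end{remark}

Section \ref{sec-ent} contains the bound of order $\sqrt n$. In Section
\ref{sec-proof} we improve it and prove Theorems \ref{t-ent}--\ref{t-clt},
relying on a replacement result established in Section \ref{sec-w}. Theorem
\ref{t-cex} is proved in Section \ref{sec-cex}. The static computations are
collected in Sections \ref{sec-range} and \ref{sec-adj}.

\section{Entropy production}\label{sec-ent}

In Sections \ref{sec-ent}--\ref{sec-cex}, $\QQ_n$ is any sequence of
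probability measures on trajectories such that
\begin{equation}\label{Q}
\cH_n:=H(\QQ_n\,|\,\PP_{\nu^n_0})=o(\sqrt n).
\end{equation}
This covers both $\PP_{\mu^n}$ and conditioned processes. Let $f_t\,\nu^n_t$ be
the law of $\eta(t)$ under $\QQ_n$, and write $\av{\cdot}_t$ for the
corresponding expectation. Set $H_n(t)=\av{\log f_t}_t$,
\begin{equation*}
D_{n,x}(t)=\sum_\xi\int c(\eta|_{B_x},\xi)
\big\{\sqrt{f_t(\eta^{x,\xi})}-\sqrt{f_t(\eta)}\big\}^2\,d\nu^n_t ,
\end{equation*}
and $D_n=\sum_xD_{n,x}$. Let $L^*_t$ be the adjoint of $L$ in $L^2(\nu^n_t)$,
and $W_t=nL^*_t\mathbf 1-\partial_t\log\nu^n_t$. All estimates are meant for
large $n$, with constants independent of $n$ and $t$. Hypothesis (H4) is not
used in this section.

The first lemma extends Yau's inequality to $\QQ_n$. It combines a
Feynman--Kac estimate, as in \cite{jm}, with the Donsker--Varadhan formula for
the Dirichlet form.

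\begin{lemma}\label{l-yau}
For all $t\le T$,
\begin{equation*}
H_n(t)+n\int_0^tD_n(s)\,ds\le2\cH_n+\int_0^t\av{W_s}_s\,ds .
\end{equation*}
\end{lemma}

\begin{proof}
Let $\mathcal E_s$ be the symmetric bilinear form with
$\mathcal E_s(F,F)=\int\{LF^2-2FLF\}\,d\nu^n_s$, so that
$D_n(s)=\mathcal E_s(\sqrt{f_s},\sqrt{f_s})$. Fix $\delta>0$, let
$g_s=\sqrt{f_s+\delta}$, and define $A_s$ by
$\int A_sF\,d\nu^n_s=\mathcal E_s(g_s,F/g_s)$ for all $F$. The elementary
inequality $(g'-g)(F'^2/g'-F^2/g)\le(F'-F)^2$ gives
$\int A_sF^2d\nu^n_s\le\mathcal E_s(F,F)$. Moreover,
\begin{equation*}
\av{A_s}_s=\mathcal E_s(g_s,g_s)-\delta\,\mathcal E_s(g_s,1/g_s)
\ge\mathcal E_s(g_s,g_s).
\end{equation*}
Let $F_s$ solve $\partial_sF_s+nLF_s+\frac12(nA_s-W_s)F_s=0$ with $F_t=g_t$.
Then
\begin{equation*}
\frac d{ds}\int F_s^2\,d\nu^n_s
=n\,\mathcal E_s(F_s,F_s)-n\int A_sF_s^2\,d\nu^n_s\ge0,
\end{equation*}
so that $\int F_0\,d\nu^n_0\le\sqrt{1+\delta}$. By the Feynman--Kac formula,
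$\int F_0\,d\nu^n_0$ is the expectation under $\PP_{\nu^n_0}$ of
$g_t(\eta(t))\exp\{\frac12\int_0^t(nA_s-W_s)(\eta(s))\,ds\}$. The entropy
inequality now yields
\begin{equation*}
\av{\log g_t^2}_t+\int_0^t\av{nA_s-W_s}_s\,ds\le2\cH_n+\log(1+\delta).
\end{equation*}
Let $\delta\downarrow0$.
\end{proof}

The next two lemmata are proved in Section \ref{sec-adj}.

\begin{lemma}\label{l-adj}
There is a cylinder function $j^*$ with $\widetilde{j^*}=-J$ such that
\begin{equation*}
|W_t-V_t(j^*,\partial_\theta\lambda)|\le C .
\end{equation*}
Moreover, $\lambda$ solves the differential equation in \eqref{back}.
\end{lemma}

Let $\Cz$ be the space of cylinder functions $v$ with $\widetilde v\equiv0$. It
contains $LF$ and $\nabla F$ for every cylinder function $F$. Let
$\mathscr G_x$ be the $\sigma$-algebra generated by $\sum_{y\in B_x}\zeta_y$
and the variables outside $B_x$. The conditional expectation
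$\sE_x=E_{\nu_\rho}[\,\cdot\,|\mathscr G_x]$ does not depend on $\rho$.

A \emph{frame} at $\rho$ is an orthonormal basis $\phi^1,\dots,\phi^{|S|-1}$ of
the centered functions in $L^2(\pi_\rho)$, whose first $q$ elements are linear
in $\zeta-\rho$. The Gram--Schmidt procedure provides a frame which depends
smoothly on $\rho\in\mathscr U$. Replacing its first $q$ elements by the normal
modes gives a \emph{normal frame}. We write
$\phi^\alpha_x=\phi^\alpha(\eta_x)$.

\begin{lemma}\label{l-exp}
{\rm(a)} Let $v\in\Cz$ be supported in an interval $I$ with at least $R+1$
sites. Then $v=\sum_{x:B_x\subset I}v_x$, where $v_x$ is supported in $I$,
depends linearly on $v$, and satisfies $\sE_xv_x=0$.

{\rm(b)} For every cylinder function $F$ and every frame at $\rho$,
\begin{equation}\label{exp}
F^\circ_\rho=v+\sum_{k=2}^{k_0}\ \sum_{\alpha_1\le\dots\le\alpha_k}
\mathfrak f_{\alpha_1\dots\alpha_k}\,
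\phi^{\alpha_1}_0\phi^{\alpha_2}_1\cdots\phi^{\alpha_k}_{k-1},
\qquad v\in\Cz .
\end{equation}
The integer $k_0$ and an interval supporting $v$ depend only on the support of
$F$. The function $v$ and the coefficients are linear in $F$ and smooth in
$\rho$ and the frame. In a normal frame,
$\mathfrak f_{\alpha\alpha}=\frac12\widetilde F''(\rho)(r_\alpha,r_\alpha)$ for
$\alpha\le q$.
\end{lemma}

\subsection{A bound of order $\sqrt n$}

This subsection adapts the argument of \cite{jm,jlt}.

\begin{lemma}\label{l-ibp}
If $\sE_xF=0$, then
$|\av F_t|\le C\{D_{n,x}(t)+n^{-2}\}^{1/2}\av{\sE_xF^2}_t^{1/2}$.
\end{lemma}

\begin{proof}
On an atom of $\mathscr G_x$, the conditional probabilities of $\nu^n_t$ are
bounded below and differ by $O(1/n)$ from those defining $\sE_x$. Let $\bar f$
be the conditional mean of $f_t$, and $w$ the oscillation of $\sqrt{f_t}$, on
the atom. The conditional mean of $Ff_t$ is bounded in absolute value by
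$C\max|F|\,\{w\sqrt{\bar f}+\bar f/n\}$. On the atom, $\max F^2\le C\sE_xF^2$.
By (H3), $\int w^2d\nu^n_t\le CD_{n,x}(t)$. The Schwarz inequality concludes
the proof.
\end{proof}

Let $I$ be as in Lemma \ref{l-exp}(a). Suppose that $v^{(x)}\in\Cz$ are
supported in $I$, and that $F_x$ does not depend on the sites of $x+I$. The two
previous lemmata give
\begin{equation}\label{ibp}
\sum_x|\av{F_x\,\tau_xv^{(x)}}_t|\le C(I)\,\{D_n(t)+1/n\}^{1/2}
\Big(\sum_x\|v^{(x)}\|_\infty^2\av{F_x^2}_t\Big)^{1/2}.
\end{equation}

A \emph{family} is a $C^1$ map $b$ from $[0,T]\times\T$ to the cylinder
functions supported in a fixed interval. We write $b_x=\tau_xb(t,x/n)$. The
family is \emph{centered} if $b(t,\theta)$ has mean zero under
$\nu_{u(t,\theta)}$. From now on, $C_0$ denotes a constant which depends on the
families involved only through their supports and supremum norms, and not on
the parameters $m$, $K$, $\varepsilon$ below. A dependence on $\varepsilon$ is
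indicated by writing $C_0(\varepsilon)$.

\begin{lemma}\label{l-conc}
Let $b$ be a centered family, $1\le m\le n^{2/3}$, and
$X_x=m^{-1/2}\sum_{|z|\le m}k(z)b_{x+z}$ with $|k|\le1$. For all $K\ge0$,
\begin{equation*}
\sum_x\av{(X_x^2-K)_+}_t\le C_0\{mH_n(t)+n\,e^{-K/C_0}\}.
\end{equation*}
Moreover, let $\delta_x$ be the total variation distance between the marginals
of $f_t\nu^n_t$ and $\nu^n_t$ on $[x-m,x+m]$. Then
$\sum_x\delta_x^2\le C_0\,mH_n(t)$.
\end{lemma}

\begin{proof}
Under $\nu^n_t$ the variables $b_x$ are bounded and finitely dependent, with
means $O(1/n)$. By Hoeffding's inequality, $X_x$ has Gaussian tails. Hence, for
some $\gamma\ge1/C_0$,
\begin{equation*}
\log\int e^{\gamma(X_x^2-K)_+}d\nu^n_t\le C_0\,e^{-K/C_0}.
\end{equation*}
Divide $\T_n$ into at most $C_0m$ classes, in each of which the $X_x$ have
disjoint supports. Apply the entropy inequality to each class and add the
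results. For the second claim, use in each class the superadditivity of the
entropy relative to a product measure, and Pinsker's inequality.
\end{proof}

A \emph{pair} $(a,b)$ consists of two centered families, $a$ depending only on
$\eta_0$ and $b$ only on sites $x\ge1$. Fix a smooth probability density
$\omega$ supported in $(1,2)$. For $m\ge2$ let
$\omega_m(z)=\int_{z/m}^{(z+1)/m}\omega$, a probability on $\Z\cap[m/2,2m]$.
Set
\begin{gather*}
a^m_y=\sum_z\omega_m(z)\,a_{y-z},\qquad b^m_y=\sum_z\omega_m(z)\,b_{y+z},\\
\cV=\sum_xa_xb_x,\qquad\cV^m=\sum_ya^m_yb^m_y .
\end{gather*}

\begin{lemma}\label{l-flow}
For $2\le m\le n^{2/3}/4$,
\begin{gather*}
|\av{\cV-\cV^m}_t|\le C_0\{D_n(t)+C/n\}^{1/2}\{m^2H_n(t)+mn\}^{1/2},\\
\av{|\cV^m|}_t\le C_0\{H_n(t)+n/m\},
\end{gather*}
where $C$ depends only on the $C^1$ norm of $b$.
\end{lemma}

\begin{proof}
We have $\cV^m=\sum_{x,z}(\omega_m*\omega_m)(z)\,a_xb_{x+z}$. The flow from
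the origin to $\omega_m*\omega_m$ is $k(z)=\sum_{z'>z}(\omega_m*\omega_m)(z')$,
$0\le z\le4m$, and
\begin{equation*}
\cV-\cV^m=\sum_yF_y\,(b_y-b_{y+1}),\qquad F_y=\sum_{z\ge0}k(z)\,a_{y-z}.
\end{equation*}
Here $b_y-b_{y+1}=\tau_y(b-\tau_1b)(t,y/n)+O(1/n)$, and $b-\tau_1b\in\Cz$ is
supported to the right of the origin. By Lemma \ref{l-conc},
$\sum_y\av{F_y^2}_t\le C_0\{m^2H_n(t)+mn\}$, so the first bound follows from
\eqref{ibp}. The second one follows from Lemma \ref{l-conc} applied to $a^m$
and $b^m$.
\end{proof}

\begin{corollary}\label{c-apriori}
If $\|G\|_{C^1}\le1$ and $2\le m\le n^{2/3}/4$, then
\begin{equation}\label{Vbound}
|\av{V_t(F,G)}_t|\le C(F)\Big\{(D_n+1/n)^{1/2}(m^2H_n+mn)^{1/2}+H_n+n/m\Big\},
\end{equation}
where $H_n$ and $D_n$ are evaluated at time $t$. Consequently,
\begin{equation}\label{apriori}
\sup_{t\le T}H_n(t)+n\int_0^TD_n(t)\,dt\le C_0\sqrt n .
\end{equation}
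\end{corollary}

\begin{proof}
Expand $F^\circ$ by \eqref{exp} in the Gram--Schmidt frame. Estimate the term
$v$ by \eqref{ibp} and each product by Lemma \ref{l-flow}. This proves
\eqref{Vbound}. With $m=\sqrt n$, Lemma \ref{l-adj} and \eqref{Vbound} give
$\av{W_t}_t\le\frac n2D_n(t)+C\{H_n(t)+\sqrt n\}$. Apply Lemma \ref{l-yau} and
Gronwall's lemma.
\end{proof}

\section{Proof of Theorems \ref{t-ent}, \ref{t-bg} and \ref{t-clt}}
\label{sec-proof}

By Lemma \ref{l-flow}, scales much smaller or much larger than $\sqrt n$ are
harmless. To isolate the others, fix $0<\varepsilon<1$, $K\ge2$, and set
\begin{equation*}
m=\varepsilon\sqrt n,\quad M=\sqrt n/\varepsilon,\quad
\bar\omega=\omega_m+\omega_M,\quad
\Theta(z)=\sum_{z'\le z}(\omega_m-\omega_M)(z').
\end{equation*}
The kernels $\Theta$ and $\sqrt n\,\bar\omega$ are bounded and supported in
$[m/2,2M]$, and their increments are $O(n^{-1/2})$. For a pair $(a,b)$, let
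\begin{equation}\label{XZ}
X_y=n^{-1/4}\sum_z\Theta(z)\,a_{y-z},\qquad
Z_y=n^{1/4}\sum_z\bar\omega(z)\,b_{y+z}.
\end{equation}
The increments of $X$ and $Z$ are $O(n^{-1/4})$ for every configuration. By
Lemma \ref{l-conc} and \eqref{apriori},
\begin{equation}\label{moments}
\frac1n\sum_y\av{X_y^2+Z_y^2}_t+
\sum_y\av{(X_{y+1}-X_y)^2+(Z_{y+1}-Z_y)^2}_t\le C_0(\varepsilon).
\end{equation}
Let $\Phi_K$ be a smooth function, equal to the identity on $[-K,K]$, with
$0\le\Phi_K'\le1$ and $\Phi_K'=0$ outside $[-2K,2K]$. Define
\begin{equation}\label{Psi}
\Psi_x=\sum_z\bar\omega(z)\,\Phi_K(X_{x-z}).
\end{equation}
Then $|\Psi_x|\le4K$, and $\Psi_x$ depends only on the sites of $[x-4M,x-m]$.
Finally, let
\begin{equation}\label{In}
\begin{aligned}
I_n(t)&=n^{-1/2}\int_0^t\sum_y\av{\Phi_K(X_y)(Z_y-Z_{y+1})}_s\,ds\\
&=n^{-1/4}\int_0^t\sum_x\av{\Psi_x\,(b_x-b_{x+1})}_s\,ds .
\end{aligned}
\end{equation}

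It is essential in the next lemma that the constant in front of the entropy
depends neither on $\varepsilon$ nor on $K$.

\begin{lemma}\label{l-red}
For every pair and every $t\le T$,
\begin{equation}\label{red}
\Big|\frac1{\sqrt n}\int_0^t\av{\cV}_s\,ds-I_n(t)\Big|\le
\frac{C_0}{\sqrt n}\int_0^tH_n(s)\,ds+C_0\sqrt\varepsilon
+\frac{C_0(\varepsilon)}K ,
\end{equation}
\begin{equation}\label{crude}
\limsup_{n\to\infty}|I_n(t)|\le
C_0K\Big(\int_0^T\!\!\int_\T\|b(s,\theta)\|^2_\infty\,d\theta\,ds\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{l-flow} and \eqref{apriori}, the contributions of $\cV-\cV^m$ and
of $\cV^M$ are bounded by the first two terms on the right of \eqref{red}.
Convolution is commutative, so $\sum_ya^m_yb^M_y=\sum_ya^M_yb^m_y$. Therefore
\begin{equation*}
\cV^m-\cV^M=\sum_y(a^m_y-a^M_y)(b^m_y+b^M_y)=\sum_y(X_y-X_{y-1})Z_y .
\end{equation*}
If we replace $X$ by $\Phi_K(X)$ and sum by parts, we obtain the first sum in
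\eqref{In}. As $|X_y-X_{y-1}|\le1$, the replacement costs at most
\begin{equation*}
\sum_y\big\{(a^m_y)^2+(a^M_y)^2+(b^m_y)^2+(b^M_y)^2\big\}\,
\mathbf 1\{|X_y|\ge K-1\}.
\end{equation*}
Let $A_y$ be one of the four averages, and $\ell\in\{m,M\}$ its scale. Then
\begin{equation*}
A_y^2\,\mathbf 1\{|X_y|\ge K-1\}\le\Big(A_y^2-\frac K\ell\Big)_+
+\frac K\ell\,\frac{X_y^2}{(K-1)^2}.
\end{equation*}
By Lemma \ref{l-conc} and \eqref{moments}, the expected cost is at most
$C_0H_n(s)+C_0(\varepsilon)\sqrt n/K$. This proves \eqref{red}. The bound
\eqref{crude} follows from the second line of \eqref{In}, \eqref{ibp} and
\eqref{apriori}.
\end{proof}

Let $E\subset(0,T)\times\T$ be a finite union of disjoint closed rectangles on
which the eigenvalues of $J'(u)$ are distinct. On $E$ we choose a smooth normal
frame at $u(t,\theta)$. Let $\psi$ be smooth, with $0\le\psi\le1$, and
supported in the interior of $E$. The following result is the main step of the
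argument. It is proved in Section \ref{sec-w}.

\begin{proposition}\label{p-main}
For all $\varepsilon$, $K$ and $t$, $I_n(t)\to0$ in each of the following
cases. In {\rm(b)} and {\rm(c)}, $\alpha,\gamma\le q$ and $G$ is smooth and
supported in the interior of $E$.
\begin{itemize}
\item[(a)] For every $(s,\theta)$, the derivative of
$\rho\mapsto E_{\nu_\rho}[b(s,\theta)]$ vanishes at $u(s,\theta)$.
\item[(b)] $a=\psi\phi^\alpha_0$ and $b=G\phi^\gamma_1$, with
$\gamma\ne\alpha$.
\item[(c)] $a=\psi\phi^\alpha_0$, $b=G\phi^\alpha_1$, and $G=0$ almost
everywhere on the set where $\Gamma^\alpha_\beta=0$ for all $\beta$.
\end{itemize}
\end{proposition}

\begin{corollary}\label{c-main}
Assume {\rm(H4)} and \eqref{Q}. For every cylinder function $F$,
\begin{equation}\label{small}
\sup_{t\le T}H_n(t)+\sup_{\|G\|_{C^1}\le1}\int_0^T|\av{V_t(F,G)}_t|\,dt
=o(\sqrt n).
\end{equation}
\end{corollary}

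\begin{proof}
By (H4), the open set on which the eigenvalues are distinct has full measure.
Given $\delta>0$, we may thus choose $E$ and $\psi$ with
$\|1-\psi^2\|_{L^2}\le\delta$. Write
\begin{equation*}
V_t(j^*,\partial_\theta\lambda)=V_t(j^*,\psi^2\partial_\theta\lambda)
+V_t(j^*,(1-\psi^2)\partial_\theta\lambda).
\end{equation*}
Expand $\partial_\theta\lambda\cdot(j^*)^\circ_u$ by \eqref{exp}, using the
normal frame in the first term and the Gram--Schmidt frame in the second. By
\eqref{ibp} and \eqref{apriori}, the components in $\Cz$ contribute
$O(n^{1/4})$ after integration in time. What remains is a sum of terms $\cV$.
Their number, supports and supremum norms are bounded independently of $E$ and
$\psi$.

In the second term we include the factor $1-\psi^2$ in $b$. By \eqref{crude},
$\limsup_n|I_n(t)|\le C_0K\delta$ for these pairs. In the first term the pairs
are
\begin{equation*}
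a=\psi\,\phi^{\alpha_1}_0,\qquad
b=\psi\,\mathfrak f_{\alpha_1\dots\alpha_k}\,
\phi^{\alpha_2}_1\cdots\phi^{\alpha_k}_{k-1}.
\end{equation*}
If $k\ge3$ or $\alpha_2>q$, we are in case (a) of Proposition \ref{p-main}. If
$k=2$ and $\alpha_1<\alpha_2\le q$, we are in case (b). Finally, for
$\alpha\le q$,
\begin{equation*}
\mathfrak f_{\alpha\alpha}
=-\frac12\,\partial_\theta\lambda\cdot J''(r_\alpha,r_\alpha)
=-\frac12\sum_\beta\Gamma^\beta_\alpha\;\partial_\theta\lambda\cdot r_\beta ,
\end{equation*}
so that \eqref{regular} puts us in case (c).

Let $h(t)=\limsup_nH_n(t)/\sqrt n$, which is bounded by \eqref{apriori}.
Lemmata \ref{l-yau}, \ref{l-adj}, \ref{l-red} and Fatou's lemma give
\begin{equation*}
\limsup_{n\to\infty}\frac1{\sqrt n}\Big\{H_n(t)+n\int_0^tD_n\Big\}\le
C_0\int_0^th+C_0\sqrt\varepsilon+\frac{C_0(\varepsilon)}K+C_0K\delta .
\end{equation*}
Let $\delta\to0$, then $K\to\infty$, and then $\varepsilon\to0$. By Gronwall's
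lemma $h\equiv0$, and hence $\int_0^T(H_n+nD_n)\,dt=o(\sqrt n)$.

Now use \eqref{Vbound} with block length $\sqrt n/\varepsilon$. It shows that
the second term of \eqref{small} is at most $C\varepsilon\sqrt n+o(\sqrt n)$
for every $\varepsilon$. The bound on the first term then follows from Lemmata
\ref{l-yau} and \ref{l-adj}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-ent}]
Apply Corollary \ref{c-main} to $\QQ_n=\PP_{\mu^n}$, for which
$\cH_n=H(\mu^n|\nu^n_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-bg}]
If the claim fails, then along a subsequence, and for some functions $G_n$, the
probability in the statement is $e^{-o(\sqrt n)}$. Since $|V_s|\le Cn$, a union
bound provides times $t_n\in n^{-1}\Z\cap[0,T]$ and signs such that the events
\begin{equation*}
\Big\{\pm\int_0^{t_n}V_s(F,G_n)(\eta(s))\,ds>\delta\sqrt n/2\Big\}
\end{equation*}
also have probability $e^{-o(\sqrt n)}$. Conditioning $\PP_{\nu^n_0}$ on them
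produces measures which satisfy \eqref{Q} and violate \eqref{small}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-clt}]
Let $t_k=kT/n$, $0\le k\le n$. By Dynkin's formula, $L\zeta_0=\nabla j$,
\eqref{euler} and \eqref{back},
\begin{equation*}
Y^n_t(\varphi_{t,t_k})-Y^n_0(\varphi_{0,t_k})=\frac1{\sqrt n}\int_0^t
V_s(j,\partial_\theta\varphi_{\cdot,t_k})(\eta(s))\,ds
+\mathcal M^k_t+O(n^{-1/2}).
\end{equation*}
By (H1), the martingale $\mathcal M^k$ has jumps $O(n^{-3/2})$, and they occur
at total rate $O(n^2)$. Its supremum thus exceeds a given $\delta>0$ with
probability at most $2e^{-cn}$. The integral is controlled by Theorem
\ref{t-bg}, uniformly in $k$. If $|t-t_k|\le T/n$, replacing $t_k$ by $t$
changes the left-hand side by $O(n^{-1/2})$. A union bound over $k$ gives
\begin{equation*}
\PP_{\nu^n_0}\Big[\sup_{t\le T}|Y^n_t(\varphi)-Y^n_0(\varphi_{0,t})|>3\delta
\Big]\le e^{-c\sqrt n}.
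\end{equation*}
By the entropy inequality, this event has $\PP_{\mu^n}$-probability at most
$\{H(\mu^n|\nu^n_0)+\log2\}/(c\sqrt n)$, which tends to zero.

Under $\nu^n_0$, the field $Y^n_0$ converges in law in $H^{-1}(\T)$ to the
white noise with covariance $\chi(u(0,\cdot))$. Since
$t\mapsto\varphi_{0,t}$ is continuous in $H^1(\T)$, the second assertion
follows.
\end{proof}

\section{Slowly varying weights}\label{sec-w}

This section is devoted to Proposition \ref{p-main}. Let $\mathscr A$ be the
space of cylinder functions $U$ with $\sE_0U=0$. By Lemma \ref{l-exp}(a), every
$v\in\Cz$ is a finite sum $\sum_i\tau_iU_i$ with $U_i\in\mathscr A$. Define the
seminorm
\begin{equation}\label{semi}
\tn v_\rho=\inf\Big\{\Big\|\sum_iU_i\Big\|_{L^2(\nu_\rho)}:
v=\sum_i\tau_iU_i,\ U_i\in\mathscr A\Big\}.
\end{equation}
We call $v$ \emph{null} at $\rho$ if $\tn v_\rho=0$. For instance, $\tau_xv-v$
is null for all $v\in\Cz$. Let $\mathscr N_\rho$ be the closure of $L\Cz$ in
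$(\Cz,\tn\cdot_\rho)$. The following result is proved in Section
\ref{sec-range}.

\begin{proposition}\label{p-range}
Fix $\rho\in\mathscr U$.
\begin{itemize}
\item[(a)] If $\widetilde F'(\rho)=0$, then $\nabla F$ is null at $\rho$.
\item[(b)] For every $\beta\le q$, the function
$\sum_{\alpha\le q}\Gamma^\alpha_\beta\,\nabla\phi^\alpha_0$ belongs to
$\mathscr N_\rho$.
\end{itemize}
\end{proposition}

For $F:\Omega_n\to\R$, let $\operatorname{osc}_yF$ be its largest oscillation
on an atom of $\mathscr G_y$, and let
\begin{equation*}
\|F\|_x=\|F\|_\infty+n^{3/4}\max_{|y-x|\le n^{1/4}}\operatorname{osc}_yF .
\end{equation*}
A \emph{weight} is a sequence of functions $\Psi_x=\Psi^n_x(t,\eta)$,
continuous in $t$, such that, uniformly in $n$, $t$ and $x$,
\begin{equation*}
\|\Psi_x\|_x\le C,\qquad\|\Psi_{x+1}-\Psi_x\|_x\le Cn^{-1/2}.
\end{equation*}
The functions \eqref{Psi} form a weight, since they do not depend on the sites
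near $x$ and the total variation of $\bar\omega$ is $O(n^{-1/2})$.

Let $d_y(t)=\{1+n^{3/2}D_{n,y}(t)\}^{1/2}$. By \eqref{apriori},
\begin{equation}\label{dbound}
\int_0^T\frac1n\sum_yd_y(t)^2\,dt\le C .
\end{equation}
For $U\in\mathscr A$ and $|y-x|\le n^{1/4}$ we have, with $C$ independent of
$U$,
\begin{equation}\label{local}
n^{3/4}|\av{F\,\tau_yU}_t|\le C\,\|F\|_x\,d_y(t)\,
\av{\tau_y\sE_0U^2}_t^{1/2}.
\end{equation}
Indeed, apply Lemma \ref{l-ibp} to $(\sE_yF)\,\tau_yU$, and estimate the
remainder using $|F-\sE_yF|\le\operatorname{osc}_yF$ and $U^2\le C\sE_0U^2$.

Given a weight and $v\in\Cz$, set
\begin{equation*}
\Lambda^n_{t,\theta}(v)=n^{3/4}\av{\Psi_x\,\tau_xv}_t,\qquad
x=\lfloor n\theta\rfloor .
\end{equation*}

\begin{lemma}\label{l-A}
Every subsequence has a further subsequence along which $\Lambda^n(v)$
converges weakly in $L^2([0,T]\times\T)$ for all $v\in\Cz$. The limits
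$\Lambda(v)$ can be chosen so that, for almost every $(t,\theta)$,
$\Lambda_{t,\theta}$ is a linear functional on $\Cz$ which is continuous for
$\tn\cdot_{u(t,\theta)}$.
\end{lemma}

\begin{proof}
By \eqref{dbound} and \eqref{local}, each $\Lambda^n(v)$ is bounded in $L^2$.
Take weak limits on a countable basis of $\Cz$ and extend them by linearity. We
may also assume that $d_{\lfloor n\theta\rfloor}(t)$ converges weakly to some
$d\in L^2$.

The difference
$\Lambda^n_{t,\theta}(\tau_1v)-\Lambda^n_{t,\theta+1/n}(v)
=n^{3/4}\av{(\Psi_x-\Psi_{x+1})\,\tau_{x+1}v}_t$
is $O(n^{-1/2})$ in $L^2$, by \eqref{local}. Hence
$\Lambda(\tau_1v)=\Lambda(v)$ almost everywhere.

Fix $U\in\mathscr A$. As $H_n=o(n)$, the second part of Lemma \ref{l-conc}
shows that $\av{\tau_{\lfloor n\theta\rfloor}\sE_0U^2}_t^{1/2}$ converges
strongly in $L^2$ to $\|U\|_{L^2(\nu_{u(t,\theta)})}$. Passing to the limit in
\eqref{local}, we get, almost everywhere,
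\begin{equation*}
|\Lambda_{t,\theta}(U)|\le C\,d(t,\theta)\,\|U\|_{L^2(\nu_{u(t,\theta)})}.
\end{equation*}
Outside a single null set, the two properties hold for all rational
combinations of countable bases of $\Cz$ and $\mathscr A$, and therefore for
all $v$ and $U$. By \eqref{semi},
$|\Lambda_{t,\theta}(v)|\le C\,d(t,\theta)\,\tn v_{u(t,\theta)}$.
\end{proof}

Let $v$ be a family with values in $\Cz$. Expanding it in a finite basis, we
obtain along such a subsequence
\begin{equation}\label{limit}
n^{-1/4}\int_0^t\sum_x\av{\Psi_xv_x}_s\,ds\longrightarrow
\int_0^t\!\!\int_\T\Lambda_{s,\theta}(v(s,\theta))\,d\theta\,ds .
\end{equation}
In particular, if each $v(s,\theta)$ is null at $u(s,\theta)$, the left-hand
side tends to zero for every weight.

We now bring in the dynamics. Let $\cL=n^{-1}\partial_t+L$. Suppose that
$F=F^n(t,\eta)$ is $C^1$ in time and changes by at most $C$ in a transition.
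Then
\begin{equation}\label{dynkin}
\av F_t-\av F_0-n\int_0^t\av{\cL F}_s\,ds=o(n^{5/4}).
\end{equation}
Indeed, the left-hand side is the $\QQ_n$-expectation of the Dynkin martingale
$\mathcal M_t$. Under $\PP_{\nu^n_0}$ the jump rate is $O(n^2)$, so
$\log E\,e^{\gamma\mathcal M_t}\le Cn^2\gamma^2$ for $|\gamma|\le1$. The
entropy inequality with $\gamma=\pm\sqrt{\cH_n+1}/n$ bounds the expectation by
$Cn\sqrt{\cH_n+1}$.

In the next two lemmata, $\Psi$ is the weight \eqref{Psi} built from
$a=\psi\phi^\alpha_0$ with $\alpha\le q$, and $\Lambda$ is any of the
corresponding limits. Constants may depend on $\varepsilon$, $K$ and $\psi$.
The variable $X_y$ is an affine function of the $\zeta_x$, whose coefficients
have increments $O(n^{-3/4})$. Therefore
\begin{equation}\label{osc}
\operatorname{osc}_xX_y\le Cn^{-3/4}\,\mathbf 1\{|x-y|\le C\sqrt n\}.
\end{equation}

\begin{lemma}\label{l-B}
For almost every $(t,\theta)$, $\Lambda_{t,\theta}$ vanishes on
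$\mathscr N_{u(t,\theta)}$.
\end{lemma}

\begin{proof}
Fix $g\in\Cz$ and a smooth function $G$, and let
$F=\sum_xG(t,x/n)\Psi_x\,\tau_xg$. Then $|F|\le Cn$ and, by \eqref{osc}, the
jumps of $F$ are bounded. By \eqref{dynkin},
$\int_0^T\av{\cL F}_t\,dt=o(n^{1/4})$. No transition changes both $\Psi_x$ and
$\tau_xg$, so
\begin{equation*}
\cL F=\sum_xG(t,x/n)\Psi_x\,\tau_xLg+\sum_xF_x\,\tau_xg,\qquad
F_x=\cL\{G(t,x/n)\Psi_x\}.
\end{equation*}
By \eqref{osc} and $|\partial_tX_y|\le Cn^{1/4}$, we have $|F_x|\le Cn^{-1/4}$.
Moreover, $F_x$ does not depend on the sites near $x$. By \eqref{ibp} and
\eqref{apriori}, the last sum contributes $O(1)$. Thus
$\iint G\,\Lambda(Lg)=0$. Since $G$ is arbitrary and $\Cz$ has a countable
basis, $\Lambda_{t,\theta}$ vanishes on $L\Cz$ for almost every $(t,\theta)$.
Lemma \ref{l-A} extends this to the closure.
\end{proof}

The next lemma says that modes with different speeds decouple. It is void for
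$q=1$.

\begin{lemma}\label{l-C}
If $\gamma\le q$ and $\gamma\ne\alpha$, then
$\Lambda_{t,\theta}(\nabla\phi^\gamma_0)=0$ almost everywhere on $E$.
\end{lemma}

\begin{proof}
Let $G$ be smooth and supported in the interior of $E$, let $b=G\phi^\gamma_1$,
and define $Z$ by \eqref{XZ}. It also satisfies \eqref{osc}. By \eqref{In} and
\eqref{limit}, $I_n(T)$ converges along the subsequence to
$\iint G\,\Lambda(\nabla\phi^\gamma_0)$. It is therefore enough to prove that
$I_n(T)\to0$.

Extend $\fc_\alpha$ and $\fc_\gamma$ smoothly outside $E$, and set
\begin{equation*}
v^a=La-\fc_\alpha\nabla a,\qquad v^b=Lb-\fc_\gamma(b-\tau_1b).
\end{equation*}
These families are null, by Proposition \ref{p-range}(a). Indeed,
$v^a=\psi\nabla\{l_\alpha\cdot(j-\fc_\alpha\zeta_0)\}$ and $l_\alpha$ is a left
eigenvector. The same applies to $v^b$, because $b-\tau_1b=\tau_1\nabla b$. We
have $\cL a_x=\fc_\alpha(t,x/n)(a_{x-1}-a_x)+v^a_x+O(1/n)$, and a similar
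formula for $b$. A summation by parts allows us to evaluate the speeds at
$(t,y/n)$, and gives
\begin{equation}\label{transport}
\begin{aligned}
\cL X_y&=\fc_\alpha(X_{y-1}-X_y)+n^{-1/4}\sum_z\Theta(z)\,v^a_{y-z}
+O(n^{-3/4}),\\
\cL Z_y&=\fc_\gamma(Z_y-Z_{y+1})+n^{1/4}\sum_z\bar\omega(z)\,v^b_{y+z}
+O(n^{-3/4}).
\end{aligned}
\end{equation}

Fix $K'\ge2$, and write $\Phi=\Phi_K$, $\widehat\Phi=\Phi_{K'}$. Let
$A_y=A(t,y/n)$, where $A$ is smooth and equal to $(\fc_\gamma-\fc_\alpha)^{-1}$
on $E$. Consider $F=\sum_yA_y\Phi(X_y)\widehat\Phi(Z_y)$. By \eqref{dynkin},
$\int_0^T\av{\cL F}_t\,dt=o(\sqrt n)$. By \eqref{osc} and Taylor's formula,
\begin{equation*}
\cL F=\sum_yA_y\big\{\Phi'(X_y)\widehat\Phi(Z_y)\,\cL X_y
+\Phi(X_y)\widehat\Phi'(Z_y)\,\cL Z_y\big\}+O(1).
\end{equation*}
Insert \eqref{transport}. The error terms add up to $O(n^{1/4})$. The terms
containing $v^a$ add up to $n^{1/4}\sum_x\Psi'_xv^a_x$, where
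\begin{equation*}
\Psi'_x=n^{-1/2}\sum_z\Theta(z)\,A_{x+z}\,\Phi'(X_{x+z})\,
\widehat\Phi(Z_{x+z}).
\end{equation*}
By \eqref{osc} and the bounds on $\Theta$, $\Psi'$ is a weight. Hence these
terms contribute $o(\sqrt n)$, by \eqref{limit}. The same holds for $v^b$, with
$\bar\omega$ in place of $n^{-1/2}\Theta$.

In the remaining terms, replace $\Phi'(X_y)(X_{y-1}-X_y)$ by
$\Phi(X_{y-1})-\Phi(X_y)$, and likewise for $Z$. By \eqref{moments}, the
expected error is $O(1)$. Then sum the first term by parts, at another cost
$O(1)$. As $A(\fc_\gamma-\fc_\alpha)=1$ near the support of $G$, we obtain
\begin{equation*}
n^{-1/2}\int_0^T\sum_y
\av{\Phi(X_y)\{\widehat\Phi(Z_y)-\widehat\Phi(Z_{y+1})\}}_t\,dt
\longrightarrow0 .
\end{equation*}
This expression differs from $I_n(T)$ by at most
\begin{equation*}
\frac{2K}{\sqrt n}\int_0^T\sum_y\Big\langle|Z_y-Z_{y+1}|\,
\frac{|Z_y|}{K'-1}\Big\rangle_t\,dt\le\frac C{K'},
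\end{equation*}
by \eqref{moments}, with $C$ independent of $K'$. Let $K'\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-main}]
By \eqref{In} and \eqref{limit}, every limit point of $I_n(t)$ has the form
$\int_0^t\!\int_\T\Lambda_{s,\theta}(\nabla b(s,\theta))\,d\theta\,ds$. In case
(a) the integrand vanishes by Proposition \ref{p-range}(a), and in case (b) by
Lemma \ref{l-C}. In case (c), Proposition \ref{p-range}(b) and Lemma \ref{l-B}
give $\sum_\gamma\Gamma^\gamma_\beta\,\Lambda(\nabla\phi^\gamma_0)=0$ almost
everywhere on $E$. By Lemma \ref{l-C}, this reduces to
$\Gamma^\alpha_\beta\,\Lambda(\nabla\phi^\alpha_0)=0$, for every $\beta$. Hence
$G\,\Lambda(\nabla\phi^\alpha_0)=0$ almost everywhere.
\end{proof}

\section{Proof of Theorem \ref{t-cex}}\label{sec-cex}

Hypothesis (H1) is clear. The uniform measure is invariant, since the jumps of
$\kappa$ form a totally asymmetric exclusion process and the other moves are
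symmetric. To check (H3), note that both $\sigma$ and $\kappa$ may be permuted
freely. If two configurations have the same totals, their numbers of sites with
$\sigma=1$, with $\sigma=-1$ and with $\kappa=1$ differ by $(i,i,-2i)$ for some
integer $i$. They are thus joined by permutations and $|i|$ reactions.

Symmetric moves carry no mean current. Hence $J=(0,p(1-p))$, where
$p=E_{\nu_\rho}[\kappa_0]$, and in particular $j^1\in\Cz$. When $u^1=0$, the
spin $\sigma$ has mean zero and variance $\varsigma=2p/(1+p)$, and
\eqref{euler} becomes
\begin{equation*}
\partial_t\{p+2p/(1+p)\}+\partial_\theta\{p(1-p)\}=0 .
\end{equation*}
Any smooth non-constant datum with values in $(0,1/2)$ gives, for short times,
a solution as in the theorem, along which the system is strictly hyperbolic. By
assumption, $\varsigma(t,\cdot)\not\equiv\varsigma(0,\cdot)$.

\begin{lemma}\label{l-frozen}
For this gas, \eqref{Q} implies that $\liminf_nH_n(t)/\sqrt n>0$.
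\end{lemma}

\begin{proof}
Suppose that $H_n(t)=o(\sqrt n)$ along a subsequence, and note that
$H_n(0)\le\cH_n$. Fix $G\in C^\infty(\T)$ and $k\in C_c^\infty((-1,1))$ with
$\int k^2=1$. For $0<\varepsilon<1$ and $M=\sqrt n/\varepsilon$, let
\begin{equation*}
X_y=M^{-1/2}\sum_zk(z/M)\,\sigma_{y+z},\qquad
F=\frac1n\sum_yG(y/n)\cos X_y .
\end{equation*}
By the second part of Lemma \ref{l-conc} and the central limit theorem,
$\av F_s\to\int G\,e^{-\varsigma(s,\theta)/2}d\theta$ for $s=0$ and $s=t$.

We have $\operatorname{osc}_xX_y\le CM^{-3/2}\mathbf 1\{|x-y|\le2M\}$, where
now $C$ does not depend on $\varepsilon$. Thus \eqref{dynkin} applies to
$n^{5/4}F$, and $\av F_t-\av F_0=\int_0^t\av{nLF}_s\,ds+o(1)$. By Taylor's
formula and a summation by parts,
\begin{equation*}
nLF=\sum_xF_x\,\tau_xj^1+O(nM^{-2}),
\end{equation*}
with $|F_x|\le CM^{-1/2}$ and $\operatorname{osc}_yF_x\le CM^{-2}$. Hence
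$\|F_x\|_x\le C\sqrt\varepsilon\,n^{-1/4}$. As $j^1\in\Cz$, \eqref{dbound} and
\eqref{local} give
\begin{equation*}
\Big|\int_\T G\,\{e^{-\varsigma(t,\theta)/2}-e^{-\varsigma(0,\theta)/2}\}\,
d\theta\Big|\le C\sqrt\varepsilon .
\end{equation*}
Since $\varepsilon$ and $G$ are arbitrary, this is a contradiction.
\end{proof}

Taking $\QQ_n=\PP_{\nu^n_0}$ gives the entropy bound of the theorem. To prove
the last assertion, let $\pi^n=\pi^{\otimes\T_n}$ and note that
\begin{equation*}
\log\frac{d\nu^n_s}{d\pi^n}(\eta(s))=\sqrt n\,Y^n_s(\lambda_s)
+n\int_\T\{\lambda_s\cdot u(s,\cdot)-P(\lambda_s)\}\,d\theta+O(1).
\end{equation*}
The integral does not depend on $s$, because its derivative is
$\int\partial_\theta\lambda\cdot J(u)\,d\theta$, which vanishes by
\eqref{onsager}. As $\pi^n$ is invariant,
$H(f_t\nu^n_t|\pi^n)\le H(\QQ_n|\PP_{\pi^n})$. This inequality reads
\begin{equation}\label{second}
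H_n(t)\le\cH_n+\sqrt n\,E_{\QQ_n}[Y^n_0(\lambda_0)-Y^n_t(\lambda_t)]+C .
\end{equation}
By Lemma \ref{l-adj}, $\varphi_{0,t}=\lambda_0$ for $\varphi=\lambda_t$.
Suppose that the assertion fails for every $c>0$. Then, along a subsequence and
for some $c_n\to0$, the event $\{Y^n_t(\lambda_t)>Y^n_0(\lambda_0)-c_n\}$ has
probability at least $1/n$. Let $\QQ_n$ be $\PP_{\nu^n_0}$ conditioned on this
event. Then $\cH_n\le\log n$, and \eqref{second} gives $H_n(t)=o(\sqrt n)$.
This contradicts Lemma \ref{l-frozen}. \qed

\section{The range of the generator}\label{sec-range}

We prove here Proposition \ref{p-range}. Fix $\rho$ and a normal frame, and
drop the index of the seminorm. Let $v\in\Cz$ be supported in an interval $I$
with at least $R+1$ sites, and let $F$ be a cylinder function which does not
depend on the sites of $I$. By Lemma \ref{l-exp}(a), $vF=\sum_xv_xF$ with
$\sE_x(v_xF)=0$. Hence
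\begin{equation}\label{product}
\tn{vF}\le C(v)\,\|F\|_{L^2(\nu_\rho)},
\end{equation}
with the same constant for all translates of $v$.

\begin{lemma}\label{l-null}
For every cylinder function $F$, the function
$\nabla F-\widetilde F'(\rho)\nabla\zeta_0$ is null, and
$LF-\widetilde F'(\rho)J'(\rho)\nabla\zeta_0$ belongs to $\mathscr N_\rho$.
\end{lemma}

\begin{proof}
Let $w=\phi^{\alpha_1}_0\cdots\phi^{\alpha_k}_{k-1}$ with $k\ge2$, and set
\begin{equation*}
w_N=\prod_{i=1}^k\bar\phi_i,\qquad
\bar\phi_i=\frac1N\sum_{x=2iN+1}^{2iN+N}\phi^{\alpha_i}_x .
\end{equation*}
Then $w-w_N\in\Cz$. For large $N$, no transition affects two factors, so
$Lw_N=\sum_i(L\bar\phi_i)\prod_{i'\ne i}\bar\phi_{i'}$. Here $L\bar\phi_i$ is
an average of translates of $L\phi^{\alpha_i}_0\in\Cz$, and the product has
$L^2$ norm at most $N^{-1/2}$. By \eqref{product}, $\tn{Lw_N}\le CN^{-1/2}$.
Shifting one factor at a time, we get in the same way
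$\tn{\nabla w_N}\le CN^{-1/2}$. Therefore $Lw\in\mathscr N_\rho$, and
$\nabla w$ is null.

By \eqref{exp}, $\nabla F^\circ_\rho$ is null and
$LF^\circ_\rho\in\mathscr N_\rho$. The first fact is the first claim. The
second claim follows from $L\zeta_0=\nabla j$ and the first claim applied to
$j$.
\end{proof}

This proves part (a) of the proposition. For part (b) we need a flow which
moves three or more factors.

\begin{lemma}\label{l-path}
Let $w=\phi^{\alpha_1}_0\cdots\phi^{\alpha_k}_{k-1}$ with $k\ge2$, and let
$\phi$ be an element of the frame. If $p:\Z\to\R$ has finite support and
vanishes on $[-3k,3k]$, then
\begin{equation*}
\tn{\textstyle\sum_zp(z)\{w\,\phi_{z+1}-\phi_0\,\tau_zw\}}^2\le
C(k)\sum_z|z|\,p(z)^2 .
\end{equation*}
\end{lemma}

\begin{proof}
Call \emph{monomial} a product of frame elements evaluated at distinct sites,
and regard its factors as particles. Distinct monomials are orthonormal. If two
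monomials differ by the exchange of sites $x$ and $x+1$, their difference is
annihilated by $\sE_x$.

We join $\phi_0\tau_zw$ to $w\phi_{z+1}$ by such exchanges. Consider the
windows $\{0,\dots,k\}$ and $z+\{0,\dots,k\}$. Carry one particle of $\tau_zw$
to the first window, then the particle $\phi$ to the second, and then the other
$k-1$ particles, one at a time, to the first. Rearrange the windows before and
after each trip as needed. Because $k\ge2$, \emph{both windows are occupied at
all times}. After erasing loops, we obtain distinct monomials $w_{z,i}$,
$0\le i\le C|z|$, where step $i$ exchanges $x_{z,i}$ and $x_{z,i}+1$. By
\eqref{semi}, the seminorm in the statement is at most
\begin{equation*}
\Big\|\sum_z\sum_ip(z)\,\tau_{-x_{z,i}}(w_{z,i}-w_{z,i-1})
\Big\|_{L^2(\nu_\rho)} .
\end{equation*}
The two extreme particles of $w_{z,i}$ lie in the two windows. A translate of
$w_{z,i}$ thus determines $z$ and the translation up to $C(k)$ choices, and
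these determine $i$. Hence each monomial occurs at most $C(k)$ times in the
last sum. The bound follows from orthonormality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-range}(b)]
Let $\phi=\phi^\beta$ and $\hat\jmath_z=l_\beta\cdot(\tau_zj-J(\rho))$, so that
$L\phi_z=\hat\jmath_{z-1}-\hat\jmath_z$. For a large integer $N$, let $k(z)=1$
if $|z|\le N$, and $k(z)=(2-\log|z|/\log N)_+$ otherwise. The function
$p(z)=k(z)-k(z+1)$ vanishes for $|z|<N$, and
\begin{equation}\label{capacity}
\sum_z|z|\,p(z)^2\le C/\log N .
\end{equation}
Define
\begin{equation*}
g=\phi_0\sum_zk(z)\,\phi_z,\qquad h=\hat\jmath_0\sum_zk(z-1)\,\phi_z .
\end{equation*}
A transition which changes $\phi_0$ takes place where $k=1$, and so preserves
$\sum_zk(z)\phi_z$. The Leibniz rule therefore holds for $g$, and gives
\begin{equation}\label{KH}
Lg=\nabla h+\mathcal R_N,\qquad
\mathcal R_N=\sum_zp(z)\{\hat\jmath_0\,\phi_{z+1}-\phi_0\,\hat\jmath_z\}.
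\end{equation}

We claim that $\tn{\mathcal R_N}\to0$. By \eqref{exp},
$\hat\jmath_0=\fc_\beta\phi_0+v+w$, where $v\in\Cz$ and $w$ is a linear
combination of monomials with at least two factors. By Lemma \ref{l-path} and
\eqref{capacity}, the contribution of $w$ tends to zero. Up to a null function,
the contribution of $\fc_\beta\phi_0+v$ is
\begin{equation*}
v\sum_zp(z)\,\phi_{z+1}+\{\fc_\beta(\phi_1-\phi_0)-v\}\sum_zp(z)\,\phi_{-z}.
\end{equation*}
By \eqref{product}, its seminorm is at most $C\{\sum_zp(z)^2\}^{1/2}$. This
proves the claim.

By \eqref{KH} and Lemma \ref{l-null},
\begin{equation}\label{almost}
\{\widetilde h'(\rho)-\widetilde g'(\rho)J'(\rho)\}\nabla\zeta_0
+\mathcal R_N\in\mathscr N_\rho .
\end{equation}
It remains to compute the expression in braces. Let $\partial_\alpha$ be the
derivative in $\lambda$ along the fixed vector $l_\alpha$. At the density
$\rho'=P'(\lambda)$,
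\begin{equation*}
\widetilde g=\partial_\beta^2P+O(|\rho'-\rho|^2),\qquad
\widetilde h=\partial_\beta^2\Pi+O(|\rho'-\rho|^2).
\end{equation*}
Indeed, the main terms are the covariances of $\phi_0$ and of $\hat\jmath_0$
with $\sum_z\phi_z$, and the remainders are products of two means which vanish
at $\rho$. At $\rho'=\rho$ we have $\partial_\alpha\rho'=r_\alpha$. Hence, by
\eqref{onsager},
\begin{equation*}
\{\widetilde h'-\widetilde g'J'\}\,r_\alpha
=\partial_\alpha\partial_\beta^2(\Pi-\fc_\alpha P)
=\partial_\beta^2\big\{l_\alpha\cdot(J(\rho')-\fc_\alpha\rho')\big\}
=\Gamma^\alpha_\beta .
\end{equation*}
The last equality holds because the function in braces is stationary at
$\rho$. Since $\zeta-\rho=\sum_{\alpha\le q}\phi^\alpha r_\alpha$, the first
term of \eqref{almost} equals
$\sum_\alpha\Gamma^\alpha_\beta\nabla\phi^\alpha_0$ for every $N$. Let
$N\to\infty$.
\end{proof}

\section{The adjoint generator}\label{sec-adj}

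\begin{proof}[Proof of \eqref{onsager} and of Lemma \ref{l-adj}]
Write $\pi(\xi)=\prod_i\pi(\xi_i)$ and
$c^*(\xi,\xi')=c(\xi',\xi)\pi(\xi')/\pi(\xi)$. Define $j^*$ by \eqref{current},
with $c^*$ in place of $c$. Exchanging $\xi$ and $\xi'$ shows that
$\widetilde{j^*}=-J$. By (H2), $\sum_{x,\xi}(c^*-c)(\eta|_{B_x},\xi)=0$.
Therefore
\begin{equation*}
L^*_t\mathbf 1=\sum_{x,\xi}c^*(\eta|_{B_x},\xi)\Big\{\exp\Big(\sum_y
\lambda_t(y/n)\cdot[\zeta(\eta^{x,\xi}_y)-\zeta(\eta_y)]\Big)-1\Big\}.
\end{equation*}
By (H1) the exponent is $O(1/n)$. Expanding the exponential and summing by
parts, we get
\begin{equation}\label{adj}
nL^*_t\mathbf 1=\sum_x\partial_\theta\lambda_t(x/n)\cdot\tau_xj^*+O(1).
\end{equation}
This identity holds for any smooth profile $\lambda:\T\to\R^q$. Its left-hand
side has mean zero under the associated product measure, so that
\begin{equation}\label{loop}
\sum_x\partial_\theta\lambda(x/n)\cdot J(P'(\lambda(x/n)))=O(1).
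\end{equation}
Thus $J\cdot d\lambda$ integrates to zero on every loop, which proves
\eqref{onsager}.

By \eqref{euler} and the symmetry of $J'\chi$, we have
$\partial_t\lambda=-\chi^{-1}J'\chi\,\partial_\theta\lambda
=-(J')^{\mathsf T}\partial_\theta\lambda$. Hence
\begin{equation*}
-\partial_t\log\nu^n_t=-\sum_x\partial_t\lambda\cdot(\zeta_x-u)
=\sum_x\partial_\theta\lambda\cdot J'(u)(\zeta_x-u),
\end{equation*}
where $\lambda$ and $u$ are evaluated at $(t,x/n)$. Adding \eqref{adj} and
\eqref{loop} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l-exp}]
(a) Work in $L^2(\pi^{\otimes I})$. A function orthogonal to the kernels of all
the $\sE_x$, $B_x\subset I$, is unchanged by the transitions inside $I$. By
(H3), it is a function of $\sum_{x\in I}\zeta_x$. Such functions are spanned by
the exponentials $\exp\{\lambda\cdot\sum_{x\in I}\zeta_x\}$, and so they are
orthogonal to $v$. Hence $v$ lies in the sum of the kernels. As the spaces are
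finite-dimensional, the $v_x$ can be chosen linearly.

(b) We first show that a function $a:S\to\R$ whose sum is preserved by all
transitions is affine in $\zeta$. Let $(n_s)_{s\in S}$ be integers with
$\sum_sn_s=0$ and $\sum_sn_s\zeta(s)=0$. There are two configurations on a long
interval whose numbers of sites in state $s$ differ by $n_s$. By (H3),
$\sum_sn_sa(s)=0$. As $\zeta$ is integer-valued, these vectors span the
annihilator of $1,\zeta^1,\dots,\zeta^q$, and the claim follows.

For a cylinder function $F$, let
$F^{(1)}=\sum_{x,\alpha}E_{\nu_\rho}[F\phi^\alpha_x]\,\phi^\alpha$. Let
$\mathscr Z$ be the span of the $\phi^\alpha$ with $\alpha>q$. Note that
$F^{(1)}\in\mathscr Z$ whenever $\widetilde F'(\rho)=0$. For $a\in\mathscr Z$,
set
\begin{equation*}
v_a=(1-\sE_0)\sum_{x\in B_0}a(\eta_x)\in\Cz .
\end{equation*}
Then $v_a^{(1)}\in\mathscr Z$ and
$E_{\pi_\rho}[a\,v_a^{(1)}]=E_{\nu_\rho}[v_a^2]$. If this vanishes, the sum of
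$a$ is preserved by all transitions, so $a$ is affine in $\zeta$, and therefore
$a=0$. Thus $a\mapsto v_a^{(1)}$ is a bijection of $\mathscr Z$, which depends
smoothly on $\rho$.

Choose $a$ with $v_a^{(1)}=(F^\circ_\rho)^{(1)}$, and expand
$F^\circ_\rho-v_a$ in monomials. Replace each monomial by the one with the same
factors, placed in increasing order at the sites $0,1,\dots$. This changes it
by an element of $\Cz$. There is no constant term, and the terms with one
factor cancel by the choice of $a$. This proves \eqref{exp}, with the stated
regularity.

Finally, in a normal frame and for $\alpha\le q$, the mean of $\phi^\gamma$ at
density $\rho+sr_\alpha$ is $s\,\delta_{\alpha\gamma}+O(s^2)$. Taking
expectations in \eqref{exp} and comparing the terms of order $s^2$ gives the
value of $\mathfrak f_{\alpha\alpha}$.
\end{proof}

\end{document}
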